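\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Stability problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Covariogram Problem is H\"older Stable\\ in the Plane and in No Higher Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The covariogram $g_K$ of a convex body $K\subseteq\E^d$ records the volumes of the intersections of $K$ with its translates. For $d\le3$ it is known to determine $K$, up to translations and reflections in a point. We prove that in the plane this determination is H\"older stable, with an absolute exponent and with no regularity assumption on the bodies. The proof is elementary and contains a new proof of Matheron's conjecture. For every $d\ge3$ we show that the problem is exponentially unstable, even for smooth bodies near a ball, and that the best modulus of continuity for smooth, positively curved bodies is logarithmic. Consequently, convex bodies can be reconstructed from noisy samples of the covariogram at a polynomial rate when $d=2$, while no method does better than a logarithmic rate when $d\ge3$.

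\medskip\noindent\emph{Mathematics Subject Classification:} 52A10, 52A20, 42B10, 60D05.

\noindent\emph{Key words and phrases:} convex body, covariogram, geometric tomography, phase retrieval, rate of convergence, stability.
\end{abstract}

\section{Introduction}

The \emph{covariogram} of a convex body $K$ in $\E^d$ is defined by
\[
g_K(x)=V(K\cap(K+x))=(\one_K*\one_{-K})(x),\qquad x\in\E^d,
\]
with $V$ the volume. It does not distinguish $K$ from its translates or from its reflections in points. Matheron \cite{M86} asked whether there is any other ambiguity, and conjectured that there is none for $d=2$.

To know $g_K$ is to know the distribution of the chord lengths of $K$ in each direction \cite{M75}, or the law of the difference of two independent uniform points of $K$ \cite{AP}, or the modulus of the Fourier transform of $\one_K$. In the last form the question is a phase retrieval problem. It arises, for instance, when the window of a quasicrystal is sought from a diffraction image \cite{BG}.

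The question now has an answer in every dimension. After the work of Nagel \cite{N}, of Bianchi, Segala and Vol\v{c}i\v{c} \cite{BSV} and of Bianchi \cite{B05}, the planar conjecture was proved by Averkov and Bianchi \cite{AB09}. In $\E^3$ uniqueness was obtained for polytopes by Bianchi \cite{B09} and very recently for all convex bodies by Liu, Lu, Sun and Yang \cite{LLSY}. For $d\ge4$ there are counterexamples \cite{B05}, although uniqueness holds among sufficiently smooth bodies of positive curvature \cite{B16}. See \cite{B23} for a survey.

Measured data, however, are incomplete and inexact. Averkov and Bianchi \cite{AB07} asked how much of the covariogram is needed to retrieve a body, and studied exact data on small sets. Bianchi, Gardner and Kiderlen \cite{BGK} gave strongly consistent algorithms which use finitely many noisy values of $g_K$. They obtained a rate of convergence for the approximation of the difference body of $K$. A rate for $K$ itself depends on the following question.

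\begin{problem}
If two convex bodies have nearly equal covariograms, how close are they, up to translations and reflections?
\end{problem}

Our purpose is to show that the answer in the plane differs in kind from the answer in all higher dimensions. Let $\Delta(K,H)$ be the least Hausdorff distance between $K$ and a translate of $H$ or of $-H$. For $R>1$ let $\KK^d(R)$ be the class of convex bodies with $R^{-1}\B^d\subseteq K\subseteq R\,\B^d$, where $\B^d$ is the unit ball. The main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $\alpha>0$ such that all $K,H\in\KK^2(R)$ satisfy
\[
\Delta(K,H)\le C\,\|g_K-g_H\|_\infty^{\alpha},
\]
where $C$ depends only on $R$.
\end{theorem}

We know of no earlier estimate of power type for this problem. Theorem~\ref{main} contains Matheron's conjecture, and its proof uses none of the uniqueness theorems above. The exponent is effective, but small, and we have not computed it. It cannot exceed $1/2$ (Remark~\ref{half}), and we do not know whether $1/2$ is admissible.

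The proof in \cite{AB09} studies the Hessian of $g_K$ for strictly convex $\CC^1$ bodies. It relies on \cite{B05} for the other bodies and for the passage from one boundary arc to the whole boundary. We argue differently. Suppose that $g_K=g_H$ and that $H$ is not a translate of $K$. Then $\bd K$ and $\bd H+\tau$ cross at least six times for an open set of vectors $\tau$. We show that for typical such $\tau$ the crossing points form a centrally symmetric set, and that its centre is $(\tau+\zeta)/2$ with $\zeta$ independent of $\tau$. This forces $K=\zeta-H$. Each step tolerates errors with only a polynomial loss. Two ingredients come from earlier work: Matheron's description of $\nabla g_K$ by inscribed parallelograms, and the idea from \cite{AB09} that inscribed symmetric hexagons determine tangent lines.

No estimate of power type holds in higher dimensions. In particular, the uniqueness theorems of \cite{B16} and \cite{LLSY} are exponentially unstable for $d\ge3$.

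\begin{theorem}\label{unstable}
Let $d\ge3$ and $r\ge2$. There are $\CC^\infty_+$ convex bodies $K_n,H_n\subseteq\E^d$, whose support functions converge to $1$ in $\CC^r(\Sp^{d-1})$, and a constant $c>0$ such that for all large $n$
\[
\Delta(K_n,H_n)\ge c\,n^{-r-1},\qquad \|g_{K_n}-g_{H_n}\|_\infty\le e^{-c\sqrt n}.
\]
\end{theorem}

For smooth bodies this is the true type of instability, apart from the power of the logarithm.

\begin{theorem}\label{smooth}
For each $d\ge3$ there is an integer $r$ with the following property. Let $K,H\in\KK^d(R)$ have support functions of $\CC^r(\Sp^{d-1})$-norm at most $R$ and principal radii of curvature at least $1/R$. If $\|g_K-g_H\|_\infty\le\eps\le1/2$, then
\[
\Delta(K,H)\le C\,|\log\eps|^{-1/(3d)},
\]
where $C$ depends only on $d$ and $R$.
\end{theorem}

These results settle whether a polynomial rate of reconstruction is possible. Suppose, as in the Gaussian case of \cite{BGK}, that $g_K$ is observed at the points of $k^{-1}\mathbb Z^d\cap[-2R,2R]^d$ with independent standard normal errors. An \emph{estimator} $\widehat K_k$ is a convex body depending measurably on these data. Its \emph{risk} is the supremum over $K\in\KK^d(R)$ of the expectation of $\Delta(\widehat K_k,K)$.

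\begin{corollary}\label{noise}
For large $k$ the following statements hold, with $c,C>0$ depending only on $d$ and $R$.
\begin{enumerate}[I.]
\item If $d=2$, some estimator has risk at most $Ck^{-\alpha/3}$.
\item If $d\ge3$, every estimator has risk at least $c(\log k)^{-6}$.
\end{enumerate}
\end{corollary}

Sections~3 and~4 contain the proof of Theorem~\ref{main}. Section~5, which can be read separately, is devoted to Theorems~\ref{unstable} and~\ref{smooth}. Corollary~\ref{noise} is derived in Section~6.

\section{Background from convex geometry}

Our general reference is \cite{S}. We write $o$ for the origin, $h_K$ for the support function of $K$, and $w_K(u)=h_K(u)+h_K(-u)$ for its width. We put $K-H=K+(-H)$ and $DK=K-K$, and $\|\cdot\|_{DK}$ is the norm with unit ball $DK$. The class $\CC^\infty_+$ consists of the convex bodies with smooth boundary and positive curvature. The positive constants $c,C$, and those implied by $O(\cdot)$, may change from line to line. Unless stated otherwise they depend only on $d$ and $R$.

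On $\KK^d(R)$ the value $g_K(x)$ is Lipschitz in $x$ and in $K$. The support of $g_K$ is $DK$, and $g_K^{1/d}$ is concave there by the Brunn--Minkowski inequality. Hence
\begin{equation}\label{lower}
g_K(x)\ge V(K)(1-\|x\|_{DK})^d\qquad(x\in DK).
\end{equation}
If $K,H\in\KK^d(R)$ and $\|g_K-g_H\|_\infty\le\eps$ with $\eps$ small, then \eqref{lower} gives $(1-C\eps^{1/d})DK\subseteq DH$, and conversely. Thus
\begin{equation}\label{width}
|w_K-w_H|\le C\eps^{1/d}\quad\text{on }\Sp^{d-1}.
\end{equation}

Now let $K$ be a planar $\CC^\infty_+$ body. Put $u(t)=(\cos t,\sin t)$ and $h_K(t)=h_K(u(t))$. The boundary point with outward normal $u(t)$ is
\[
z_K(t)=h_K(t)u(t)+h_K'(t)u(t+\pi/2),
\]
and we call $t$ its \emph{normal angle}. For $x\in\inte DK\setminus\{o\}$ exactly one parallelogram with counterclockwise vertices $p,\ p+x,\ p+x+y,\ p+y$ is inscribed in $K$. Along the counterclockwise arc from $p$ to $p+x$ the normal turns by less than $\pi$, and this distinguishes $[p,p+x]$ from the other chord with vector $x$. By a formula of Matheron \cite{M86} (see \cite[Section~3]{AB09}), $g_K$ is differentiable at $x$ and
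\begin{equation}\label{grad}
\nabla g_K(x)\ \text{ is the counterclockwise rotation of $y$ by }\pi/2 .
\end{equation}

\section{Common boundary points of two planar bodies}

By approximation it suffices to prove Theorem~\ref{main} for $\CC^\infty_+$ bodies. In this section and the next, $K,H\in\KK^2(R)$ are such bodies and $\|g_K-g_H\|_\infty\le\eps$. No bound on their curvature is used.

Let $\eta>0$ be sufficiently small in terms of $R$. We call a quantity
\begin{itemize}
\item \emph{substantial} if it is at least $\eta^m$,
\item \emph{moderate} if its norm is at most $\eta^{-m}$,
\item \emph{negligible} if its norm is at most $\eta^{-m}\eps^{1/m}$.
\end{itemize}
Here $m$ is an absolute constant, which may differ from one occurrence to another. We write $x\approx y$ when $x-y$ is negligible. We assume that
\begin{equation}\label{N}
\eps\le\eta^N,
\end{equation}
where the absolute constant $N$ is chosen last. Only finitely many values of $m$ occur. So we can take $N$ so large that each negligible quantity below is much smaller than each substantial one.

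For $\tau\in\E^2$ put
\[
M_\tau=K\cap(H+\tau),\qquad f_\tau(t)=h_K(t)-h_H(t)-\ip{\tau}{u(t)} .
\]
By \eqref{width}, $f_\tau(t+\pi)\approx-f_\tau(t)$. Let $\varphi(t)=\frac12(f_o(t)-f_o(t+\pi))$, so that $\varphi\approx f_o$, and let
\[
P_t=\{\tau:\ip{\tau}{u(t)}<\varphi(t)\},\qquad \ell_t=\bd P_t .
\]
The two sides of the line $\ell_t$ are $P_t$ and $P_{t+\pi}$. A \emph{test triangle} is a non-empty bounded set of the form $P_{t_1}\cap P_{t_2}\cap P_{t_3}$.

\begin{lemma}\label{six}
Let $\rho\ge\eta$, and let $\tau+\rho\B^2$ lie in the test triangle $P_{t_1}\cap P_{t_2}\cap P_{t_3}$. Then the values of $f_\tau$ at the six angles $t_i,t_i+\pi$, taken in cyclic order, alternate in sign and have modulus at least $\rho/2$. Moreover, $\tau+\frac\rho4\B^2\subseteq K-H$, and $M_\tau$ contains a disc of radius $c\rho$.
\end{lemma}

\begin{proof}
The vectors $u(t_i)$ positively span $\E^2$, so they alternate with their opposites. This gives the first assertion. The signs persist for all $\tau'\in\tau+\frac\rho4\B^2$.

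Suppose that $K$ and $H+\tau'$ were strictly separated by a line with normal $v$. The difference of their support functions would then be strictly monotone on every line parallel to $v$ which misses $o$. So $f_{\tau'}$ would change sign only twice. Hence $\tau'\in K-H$.

It follows that $\tau\in(1-c\rho)(K-H)$. A common point of $(1-c\rho)K$ and $(1-c\rho)H+\tau$ is the centre of the required disc.
\end{proof}

In particular, a test triangle containing a disc of radius $2\eta$ lies in $6R\,\B^2$. To see this, apply the lemma to the points of its half-size copy about the centre of the disc.

We shall avoid the translations for which the two boundaries nearly touch. Put
\[
\Sigma=\{z_K(s)-z_H(t):|s-t|\le\eta\}+\eta\B^2 .
\]
Divide the circle of normal angles into $O(1/\eta)$ arcs $J$ of equal length at most $\eta$. The points $z_K(s)-z_H(t)$ with $s\in J$ and $|s-t|\le\eta$ lie within $O(\eta)$ of a segment. The lengths of these segments add up to $O(1)$, since the perimeters of $K$ and $H$ are bounded. Therefore
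\begin{equation}\label{cover}
\Sigma+\eta\B^2\ \text{ is covered by $O(1/\eta)$ open discs of radius $\eta$.}
\end{equation}
We call $\tau$ \emph{regular} if $\tau\notin\Sigma$ and $\tau+\eta\B^2$ lies in a test triangle. The regular vectors form an open set. For a regular $\tau$, with $H'=H+\tau$, the definition of $\Sigma$ gives
\begin{equation}\label{trans}
\begin{gathered}
\text{if $p\in\bd K$, $q\in\bd H'$ and $|p-q|\le\eta$,}\\
\text{then the normals at $p$ and $q$ make an angle larger than $\eta$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{cross}
Let $\tau$ be regular. Then $\bd K\cap\bd H'$ consists of $2k$ points $p_1,\dots,p_{2k}$, in counterclockwise order, where $k\ge3$ is odd and moderate. The function $f=f_\tau$ has exactly $2k$ zeros $\omega_1<\dots<\omega_{2k}$ in a period. Put $p_{j+2k}=p_j$ and $\omega_{j+2k}=\omega_j+2\pi$. With a suitable numbering the following statements hold.
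\begin{enumerate}[I.]
\item The point $p_j$ maximizes $\ip{\cdot}{u(\omega_j)}$ on $M_\tau$, and $\omega_{j+k}\approx\omega_j+\pi$.
\item The normal angles $\mu_j$ of $K$ and $\nu_j$ of $H'$ at $p_j$ lie in $(\omega_{j-1},\omega_{j+1})$, on opposite sides of $\omega_j$ and at substantial distance from the zeros of $f$. The sign of $\nu_j-\mu_j$ alternates with $j$, and $\eta<|\nu_j-\mu_j|\le\pi-c\eta$.
\item Any three distinct points $p_j$ span a triangle of substantial area. A point at negligible distance from both boundaries is at negligible distance from some $p_j$.
\item If $1\le j-i\le k-1$, then $\pi-(\mu_j-\mu_i)$, $\pi-(\nu_j-\nu_i)$ and $1-\|p_j-p_i\|_{DK}$ are substantial.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_K(\theta)$ and $r_{H'}(\theta)$ be the radial functions about the centre of a disc of radius $c\eta$ in $M_\tau$. At a boundary point of either body the normal angle $t$ satisfies $|\theta-t|\le\pi/2-c\eta$, and $(\log r)'=\tan(\theta-t)$. So both radial functions have moderate derivatives. By \eqref{trans},
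\[
|(\log r_K-\log r_{H'})'|>\eta\quad\text{wherever}\quad|r_K-r_{H'}|\le\eta .
\]
Hence the zeros of $r_K-r_{H'}$ are simple, and
\begin{equation}\label{gap}
|r_K-r_{H'}|>\eta\ \text{ somewhere between any two of them.}
\end{equation}
Thus the crossing points are at substantial mutual distances, and their number $2k$ is even and moderate. We also obtain the bounds on $|\nu_j-\mu_j|$ and the second assertion of III.

At the normal angle of a point of $\bd M_\tau\cap\inte H'$ we have $f<0$, and at that of a point of $\bd M_\tau\cap\inte K$ we have $f>0$. The remaining normals of $M_\tau$ fill the arcs between $\mu_j$ and $\nu_j$. Take $p_j$ as the origin for a moment. Along the segment from $u(\mu_j)$ to $u(\nu_j)$ the convex function $h_K$ strictly increases from $0$, and $h_{H'}$ strictly decreases to $0$. So $f$ has exactly one zero $\omega_j$ on this arc, and $f(\mu_j)<0<f(\nu_j)$. Lemma~\ref{six} now gives $k\ge3$.

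The function $f$ is $C$-Lipschitz, and
\begin{equation}\label{simple}
f(t)^2+f'(t)^2=|z_K(t)-z_H(t)-\tau|^2>\eta^2 .
\end{equation}
Hence $|f|>\eta$ somewhere between consecutive zeros, and any $t$ with $|f(t)|\le\eta/2$ is within $2|f(t)|/\eta$ of a zero. Since $f(t+\pi)\approx-f(t)$, we get $\omega_{j+k}\approx\omega_j+\pi$. Also $f$ has opposite signs on opposite intervals between zeros, so $k$ is odd.

Follow $\bd H'$ from $p_j$ to $z_{H'}(\mu_j)$, through the normal angles between $\nu_j$ and $\mu_j$. The function $\ip{\cdot}{u(\mu_j)}$ increases along this arc. By \eqref{trans} the arc is longer than $\eta$, and on its initial piece of length $\eta$ the rate of increase is at least $c\eta$. So $f(\mu_j)\le-c\eta^2$, and likewise $f(\nu_j)\ge c\eta^2$. This completes I and II.

The polygon with vertices $p_j$ lies in $M_\tau$, so its exterior angles exceed $\eta$. One of them is at most $\pi/3$, and the sides are substantial. So the area of the polygon is substantial, and therefore so is each interior angle. Thus three consecutive vertices span a substantial area. Among the triangles spanned by the vertices of a convex polygon, the least area is attained by three consecutive vertices. This proves III.

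For IV let $\mu_i\in(\omega_a,\omega_{a+1})$ and $\mu_j\in(\omega_b,\omega_{b+1})$. Since $f<0$ on both intervals, $b-a$ is even. Also $b-a\le j-i+1\le k$, so $b+1\le a+k$. Now I and II show that $\pi-(\mu_j-\mu_i)$ is substantial. The same argument applies to $\nu_j-\nu_i$.

Finally, suppose that $\ip{p_j-p_i}{u(t)}\ge w_K(u(t))-\eta^5$ for some $t$. Then $p_j$ is within $O(\eta^5)$ of the supporting lines of both $K$ and $H'$ with normal angle $t$. So $f(t)=O(\eta^5)$, and $t=\omega_l+O(\eta^4)$ for some $l$. Thus $p_j$, and by I also $p_l$, is within $O(\eta^4)$ of the common supporting line with normal angle $\omega_l$. On the rays through $[p_j,p_l]$ both boundaries lie between this segment and that line. So $|r_K-r_{H'}|=O(\eta^3)$ there, and \eqref{gap} forces $p_j=p_l$. In the same way $p_i=p_{l+k}$, contrary to $1\le j-i\le k-1$.
\end{proof}

Apart from \eqref{width}, the covariogram enters the proof only through the next lemma. It holds equally with $K$ and $H$ interchanged.

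\begin{lemma}\label{par}
Let a parallelogram with side vectors $x,y$ be inscribed in $K$, where $\det(x,y)>0$ and both $|x|$ and $1-\|x\|_{DK}$ are substantial. Then its area is substantial, and some parallelogram with side vectors $x'\approx x$ and $y'\approx y$ is inscribed in $H$.
\end{lemma}

\begin{proof}
The set $K\cap(K+x)$ lies in the strip bounded by the two sides parallel to $x$. Its area is substantial by \eqref{lower}. This gives the first assertion.

The functions $G_K=\sqrt{g_K}$ and $G_H=\sqrt{g_H}$ differ by at most $\sqrt\eps$. Both are concave and differentiable on a disc of substantial radius about $x$. Let $x'$ maximize
\[
G_H(x')-\ip{\nabla G_K(x)}{x'-x}-|x'-x|^2
\]
on this disc. The maximum is at least $G_K(x)-\sqrt\eps$, and by concavity it is at most $G_K(x)+\sqrt\eps-|x'-x|^2$. So $x'\approx x$. In particular $x'$ is interior to the disc, and $\nabla G_H(x')=\nabla G_K(x)+2(x'-x)$. Hence $\nabla g_H(x')\approx\nabla g_K(x)$, and \eqref{grad} applies.
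\end{proof}

For regular $\tau$ we define
\[
\zeta(\tau)=\frac1k\sum_{j=1}^{2k}p_j-\tau .
\]
The next lemma says that the crossing points form an almost centrally symmetric set.

\begin{lemma}\label{sym}
If $\tau$ is regular, then $p_j+p_{j+k}\approx\tau+\zeta(\tau)$ for every $j$.
\end{lemma}

\begin{proof}
Call a quadruple of integers $i<j<l<n<i+2k$ \emph{closed} if $p_i+p_l\approx p_j+p_n$. We first show that each pair $(i,j)$ with $1\le j-i\le k-1$ extends to a closed quadruple.

Put $x=p_j-p_i$. The two bodies play symmetric roles, so we may assume that the arc of $\bd H'$ from $p_i$ to $p_{i+1}$ lies outside $K$. Then the arc of $\bd H'$ from $p_i$ to $p_j$ makes substantial angles with its chord at both ends. This follows from Lemma~\ref{cross}.II if $j=i+1$, and from Lemma~\ref{cross}.III otherwise. By Lemma~\ref{cross}.IV the sum of the two angles is substantially smaller than $\pi$. Thus
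\begin{equation}\label{angles}
-\ip{x}{u(\nu_i)}\ \text{ and }\ \ip{x}{u(\nu_j)}\ \text{ are substantial.}
\end{equation}

Since $\mu_j-\mu_i<\pi$, there is a counterclockwise parallelogram $p_i,p_j,p_j+y,p_i+y$ inscribed in $K$. Let $q,q+x',q+x'+y',q+y'$ be the parallelogram in $H'$ provided by Lemma~\ref{par}, and put $v=q-p_i$. We claim that $v\approx o$. Since $q$ and $q+x'$ belong to $H'$,
\begin{equation}\label{side}
\ip{v}{u(\nu_i)}\ \text{ and }\ \ip{v}{u(\nu_j)}\ \text{ have negligible positive parts.}
\end{equation}
The outward unit normal $e$ of the side $[p_i,p_j]$ is a combination of $u(\nu_i)$ and $u(\nu_j)$ with moderate non-negative coefficients. So $\ip ve$ has negligible positive part.

We can exchange the two chords in this argument. Indeed, $1-\|x'\|_{DH}$ is substantial, so the angle between the normals at $q$ and $q+x'$ is also substantially smaller than $\pi$. We obtain $\ip ve\approx0$. Now \eqref{angles} and \eqref{side} give $v\approx o$.

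Thus $p_j+y$ and $p_i+y$ are at negligible distance from both boundaries. By Lemma~\ref{cross}.III we have $p_j+y\approx p_l$ and $p_i+y\approx p_n$ for some $l$ and $n$. The parallelogram has substantial area, so the cyclic order is preserved, and we have a closed quadruple $(i,j,l,n)$.

For $i<j<i+2k$ let $\theta(i,j)$ be the direction angle of $p_j-p_i$. We choose its real values so that it increases in each index and $\theta(j,i+2k)=\theta(i,j)+\pi$. By Lemma~\ref{cross}.III each increase is substantial. A closed quadruple satisfies
\[
\theta(l,n)\approx\theta(i,j)+\pi,\qquad\theta(i,n)\approx\theta(j,l).
\]
Let $(i,j,l,n)$ and $(i,j',l',n')$ be closed, with $j<j'$. If $n'\le n$, the first relation gives $l'>l$, and then the second gives $n'>n$, a contradiction. So $n<n'$.

Fix a closed quadruple $(i,i+1,l,n)$. Apply the last observation to closed quadruples beginning with $(i,j)$, for $j=i+1,\dots,i+k-1$. Their last entries strictly increase and are at most $i+2k-1$. Hence $n\le i+k+1$. The same argument with the orientation reversed, keeping $p_{i+1}$ fixed, gives $l\ge i+k$. Since $l<n$, we have $l=i+k$ and $n=i+k+1$. Thus $p_i+p_{i+k}\approx p_{i+1}+p_{i+1+k}$ for all $i$. The lemma follows because $k$ is moderate.
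\end{proof}

We now show that $\zeta$ is nearly locally constant. Let $\Omega$ be the set of those $\tau\notin\Sigma+\eta\B^2$ for which $\tau+2\eta\B^2$ lies in a test triangle. All vectors within $\eta$ of a point of $\Omega$ are regular.

\begin{lemma}\label{der}
The map $\zeta$ is smooth on $\Omega$, and $\int_\Omega\|d\zeta\|=O(\eta)$.
\end{lemma}

\begin{proof}
The crossings are transversal, so each $p_j$ is locally a smooth function of $\tau$. Since $p_j\in\bd K$ and $p_j-\tau\in\bd H$, its differential is the projection $\Pi_j$ onto the tangent direction of $K$ along that of $H'$. By Lemma~\ref{cross}.II, the $\Pi_j$ and $d\zeta$ are moderate.

Let $\gamma$ be a high absolute power of $\eta$, to be fixed below. The exponents implicit in ``moderate'' and ``substantial'' in this proof do not depend on $\gamma$. Call a point of $\bd K$ or $\bd H$ \emph{bent} if the normal turns by more than $\gamma$ along the arc of length $2\gamma^2$ centred there. By Fubini's theorem the bent points have total length $O(\gamma)$. Hence the vectors $p-q$, with $p\in\bd K$, $q\in\bd H$ and $p$ or $q$ bent, form a set of area $O(\gamma)$. It suffices to prove that $Z=d\zeta(\tau)$ is a moderate multiple of $\gamma$ for each $\tau\in\Omega$ outside this set. The integral is then a moderate multiple of $\gamma$, and we fix $\gamma$ so that it is at most $\eta$.

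On the disc of radius $\gamma^3$ about $\tau$ the points $p_j$ and $p_j-\tau$ travel less than $\gamma^2$ along the boundaries. So each $\Pi_j$ changes by a moderate multiple of $\gamma$. By Lemma~\ref{sym} and \eqref{N}, the function $p_j+p_{j+k}-\tau-\zeta(\tau)$ has norm at most $\gamma^4$ on this disc. Therefore $Z$ differs from
\[
Z_j=\Pi_j+\Pi_{j+k}-I
\]
by a moderate multiple of $\gamma$, for every $j$. Put $N_j=\Pi_j-\Pi_{j+k}$. The $\Pi_j$ are idempotent and have trace one, so
\[
\tr Z=\tr N_j=\tr(Z_jN_j)=0 .
\]
The trace form is non-degenerate on the three-dimensional space of traceless matrices. So it remains to show that
\begin{equation}\label{indep}
\|\lambda_1N_1+\lambda_2N_2+\lambda_3N_3\|\ \text{ is substantial whenever }\max_j|\lambda_j|=1 .
\end{equation}

For $v=u(t+\pi/2)$ a direct computation gives
\[
\det(v,\Pi_jv)=\operatorname{sign}(\nu_j-\mu_j)\,q_j(t),\qquad
q_j(t)=\frac{\sin(t-\mu_j)\sin(t-\nu_j)}{|\sin(\nu_j-\mu_j)|}.
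\]
Since $k$ is odd, $\det(v,N_jv)=\pm Q_j(t)$, where $Q_j=q_j+q_{j+k}$. So it is enough to find a substantial value of $|\sum_j\lambda_jQ_j|$.

Let $\beta_j\in(\omega_j,\omega_{j+1})$ be the normal angle of the side $[p_j,p_{j+1}]$ of the polygon of crossing points, and put $J_j=[\beta_{j-1},\beta_j]$. This interval contains $\mu_j$ and $\nu_j$, so it contains $\omega_j$ with a substantial margin. By Lemma~\ref{sym}, $\beta_{j+k}\approx\beta_j+\pi$. Hence $J_1,J_2,J_3$ overlap only negligibly modulo $\pi$, and the formula for $q_j$ gives the following facts.
\begin{itemize}
\item The number $-Q_j(\omega_j)$ is substantial.
\item Outside $\inte J_j$ modulo $\pi$, the negative part of $Q_j$ is negligible.
\item At substantial distance from $J_j$ modulo $\pi$, the value of $Q_j$ is substantial.
\end{itemize}
After a change of sign, either one coefficient $\lambda_i$ is non-positive and the other two are non-negative, or all three are positive. In the first case evaluate at $\omega_i$. All three terms are non-negative there, and one is substantial. In the second case evaluate at $\beta_2$, $\beta_0$ or $\beta_1$, according as $\lambda_1$, $\lambda_2$ or $\lambda_3$ equals $1$. That term is substantial, and the other two have negligible negative parts. This proves \eqref{indep}.
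\end{proof}

\section{Stability result for planar bodies}

The set $\Sigma$ may cut a test triangle into many pieces. The next lemma shows that $\zeta$ takes nearly the same value on most of them.

\begin{lemma}\label{const}
Let $\rho=\eta^{1/30}$. Let $D,D'$ be discs of radius $\rho$ such that the concentric discs of radius $2\rho$ lie in one test triangle. Choose $\tau\in D$ and $\tau'\in D'$ independently and uniformly. Then, with probability $1-O(\rho)$, both vectors are regular and $|\zeta(\tau)-\zeta(\tau')|\le\rho$.
\end{lemma}

\begin{proof}
Let $S=[\tau,\tau']$. Lemma~\ref{six} applies with radius $\rho$ at every point of $S$. For each $\lambda\in[0,1]$ the point $(1-\lambda)\tau+\lambda\tau'$ has density $O(\rho^{-2})$. So the expected integral over $S$ of a non-negative function is at most $C\rho^{-2}$ times its integral over the plane. If $S$ meets a given disc of radius $s\le1$, then the values of $\lambda$ giving points of the doubled disc have measure at least $cs$. Hence this event has probability $O(s\rho^{-2})$.

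Take a net of equally spaced angles with spacing of order $\rho^{10}$. For two adjacent net angles, the vectors $y$ with $|f_y|\le\rho^{25}$ at both form a set of diameter $O(\rho^{15})$. There are $O(\rho^{-10})$ such sets. By \eqref{cover}, Lemma~\ref{der} and Markov's inequality, the following statements hold with probability $1-O(\rho)$.
\begin{enumerate}[(a)]
\item The segment $S$ meets at most $\rho^{-3}$ of the discs in \eqref{cover}, and its endpoints lie in none of them.
\item $\int_{S\cap\Omega}\|d\zeta\|\le\rho^2$.
\item For no $y\in S$ is $|f_y|\le\rho^{25}$ at two adjacent net angles.
\end{enumerate}
The discs cover at most $\rho^{-3}$ disjoint open intervals of $S$, each of length at most $2\eta\rho^{-3}\le\rho^{25}$. The rest of $S$ lies in $\Omega$. By (b) it suffices to prove that $|\zeta(y)-\zeta(y')|=O(\rho^9)$ for the endpoints $y,y'$ of each such interval.

Consider a gap between two consecutive angles among the six of Lemma~\ref{six}. By (c) it contains two net angles, at most two steps apart, at which $f_y$ has opposite signs and modulus larger than $\rho^{25}$. The function $f_{y'}$ has the same signs there. So $f_y$ and $f_{y'}$ have zeros $\omega$ and $\omega'$ in this gap with $|\omega-\omega'|=O(\rho^{10})$. By Lemmas~\ref{cross}.I and~\ref{sym},
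\[
\ip{y+\zeta(y)}{u(\omega)}\approx h_{M_y}(\omega)-h_{M_y}(\omega+\pi),
\]
and likewise for $y'$ and $\omega'$. The function $h_{M_y}(t)$ is $R$-Lipschitz in $t$. It is concave and bounded in $y\in K-H$, and therefore $O(1/\rho)$-Lipschitz on $S$. It follows that
\[
\ip{\zeta(y)-\zeta(y')}{u(\omega)}=O(\rho^{10}).
\]
Use this for two adjacent gaps. The zeros of $f_y$ are at distance at least $c\rho$ from the six angles, so the two vectors $u(\omega)$ have determinant of modulus at least $c\rho$. This gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\delta$ be small in terms of $R$, and put $\rho=\delta^5$ and $\eta=\rho^{30}$. We show that \eqref{N} implies $\Delta(K,H)=O(\delta)$. This proves the theorem with $\alpha=1/(150N)$.

Suppose that the half-planes $\{\tau:\ip{\tau}{u(t)}\ge\varphi(t)-\delta\}$ have a common point $\tau$. Since $\varphi(t+\pi)=-\varphi(t)$, we get $|f_\tau|\le2\delta$, and we are done. Otherwise, by Helly's theorem, three of these half-planes have empty intersection. Any two of them meet, so their complements intersect in a triangle. Thus some test triangle $T_0$ contains a disc of radius $\delta$. Let $D_0$ be the concentric disc of radius $\rho$. Lemma~\ref{const} with $D=D'=D_0$ provides a vector $\zeta_0$ such that $|\zeta-\zeta_0|\le\rho$ on a proportion $1-O(\rho)$ of $D_0$. We shall prove that
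\begin{equation}\label{goal}
h_K(t)\le h_{\zeta_0-H}(t)+O(\delta)\qquad\text{for every }t .
\end{equation}
By \eqref{width} the reverse inequality follows, and with it the theorem.

\emph{Step 1: a chain of test triangles.} We use the following exchange rule. Let $T$ be a test triangle which meets $P_t$. Then $-u(t)$ is not one of the three outward normals of $T$, so it lies strictly between two of them. The corresponding two half-planes and $P_t$ intersect in a test triangle which contains $T\cap P_t$.

We prove \eqref{goal} for $t$ and $t+\pi$ together. So we may assume that $T_0\cap P_t$ contains a disc of radius $\delta/3$. By the exchange rule this disc lies in a test triangle $T_1=P_t\cap P_{t_1}\cap P_{t_2}$. Since $T_1\subseteq6R\,\B^2$, its sides and angles are at least $c\delta$. Put $t'=t+\delta^2$. The function $\varphi$ is Lipschitz, so $T_2=P_{t'}\cap P_{t_1}\cap P_{t_2}$ is a test triangle containing the concentric disc of radius $\delta/4$. Let $D_1$ be the concentric disc of radius $\rho$.

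The middle third of the side of $T_1$ on $\ell_t$ contains a point at distance at least $c\delta^3$ from each of $\ell_{t'}$, $\ell_{t_1}$ and $\ell_{t_2}$. Hence $T_1\cap P_{t'+\pi}$ or $T_2\cap P_{t+\pi}$ contains a disc of radius $c\delta^3$. Call its centre $\tau_2$. By the exchange rule this disc lies in a test triangle $T_3$, two of whose half-planes are $P_t,P_{t'+\pi}$ in the first case and $P_{t'},P_{t+\pi}$ in the second. The point $\tau_3=\ell_t\cap\ell_{t'}$ is a vertex of $T_3$. Let $D_2$ and $D_3$ be the discs of radius $\rho$ about $\tau_2$ and $(1-\delta)\tau_3+\delta\tau_2$.

Lemma~\ref{const} applies to each of the pairs $(D_0,D_1)$, $(D_1,D_2)$ and $(D_2,D_3)$. Choosing independent random points in the four discs, we find a regular $\tau\in D_3$ with
\begin{equation}\label{zeta}
|\zeta(\tau)-\zeta_0|\le4\rho .
\end{equation}

\emph{Step 2: $M_\tau$ nearly reaches the supporting line of $K$.} Let $\tau_3^*\approx\tau_3$ be the solution of $f_{\tau_3^*}(t)=f_{\tau_3^*}(t')=0$. Then $K$ and $H+\tau_3^*$ lie in a common wedge with normal angles $t,t'$, and both touch both of its sides. For each body, the boundary arc with normal angles in $[t,t']$ cuts off from the wedge a closed region containing the apex. This region lies within $O(\delta^2)$ of the line of the first side.

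Consider a body whose point of contact with the first side is nearest to the apex. It meets the region cut off by the other body, and it is too wide to be contained in that region. So it meets the arc of the other body. Therefore
\[
h_{M_{\tau_3^*}}(t)\ge h_K(t)-O(\delta^2).
\]
We can write $\tau=(1-\delta)\tau_3^*+\delta\tau_2^*$ with $|\tau_2^*-\tau_2|\le2\delta^4$. By Lemma~\ref{six}, $M_{\tau_2^*}\ne\emptyset$. By convexity, $M_\tau\supseteq(1-\delta)M_{\tau_3^*}+\delta M_{\tau_2^*}$. Hence
\begin{equation}\label{reach}
h_{M_\tau}(t)\ge h_K(t)-O(\delta).
\end{equation}

\emph{Step 3: conclusion.} Since $\tau+\rho\B^2\subseteq T_3$, the function $f_\tau$ has opposite signs at $t$ and $t'$. So it has a zero $\omega_j\in(t,t')$. By \eqref{reach} and Lemma~\ref{cross}.I, $\ip{p_j}{u(t)}\ge h_K(t)-O(\delta)$. On the other hand, Lemma~\ref{sym} gives
\[
p_j\approx\zeta(\tau)-(p_{j+k}-\tau)\in\zeta(\tau)-H .
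\]
Together with \eqref{zeta} this proves \eqref{goal} at $t$. Steps 2 and 3 apply, with the same $\tau$, to the angles $t+\pi$ and $t'+\pi$.
\end{proof}

\section{Results in higher dimensions}

The bodies in Theorem~\ref{unstable} are balls with two perturbations, one of which is reflected. A reflection of this kind is used in \cite{AB07} to obtain covariograms which agree near the origin and near the boundary of their support. We let the two perturbations oscillate in a third direction, at frequencies which cannot resonate.

\begin{proof}[Proof of Theorem~\ref{unstable}]
In this proof constants depend only on $d$ and $r$. A function is \emph{Gevrey} if its derivatives of order $j$ are bounded by $C^{j+1}(j!)^2$. This class contains cut-off functions and is closed under products, reciprocals and compositions. The implicit function theorem holds in it \cite{Ko}.

For $i=1,2$ let $\chi_i$ be an odd Gevrey function which is supported in the balls of radius $1/10$ about the basis vectors $\pm e_i$ and equals $1$ near $e_i$. Put $\lambda=n^{-r-1}$ and
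\[
K^\pm=\{x:|x|^2\le1+\lambda\chi_1(x)\cos(nx_3)\pm\lambda\chi_2(x)\cos(2nx_3)\}.
\]
The perturbation tends to $0$ in $\CC^r$. So for large $n$ these are $\CC^\infty_+$ convex bodies, and their support functions tend to $1$ in $\CC^r$. We take $K_n=K^+$ and $H_n=K^-$.

We have $h_{K^\pm}(e_2)=\sqrt{1\pm\lambda}$, while $h_{K^+}=h_{K^-}$ outside the caps of angular radius $1/2$ about $\pm e_2$. So $h_{K^+}-h_{K^-}$ is at distance at least $c\lambda$ from every linear function. The same holds for $K^+$ and $-K^-$, with $e_1$ in place of $e_2$. Hence $\Delta(K^+,K^-)\ge c\lambda$.

The functions $\one_{K^\pm}$ have the same even part. Their odd parts are $\phi_1\pm\phi_2$, where $\phi_1(x)=\Phi_1(x,nx_3)$, $\phi_2(x)=\Phi_2(x,2nx_3)$ and
\begin{align*}
\Phi_i(x,\theta)&=\tfrac12\one\{|x|^2\le1+\lambda\chi_i(x)\cos\theta\}-\tfrac12\one\{|x|^2\le1-\lambda\chi_i(x)\cos\theta\}\\
&=\tfrac\lambda2\,\chi_i(x)\cos\theta\int_{-1}^1\delta_0\bigl(|x|^2-1-s\lambda\chi_i(x)\cos\theta\bigr)\,ds .
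\end{align*}
Here $\delta_0$ is the Dirac measure. Consequently $g_{K^+}-g_{K^-}=-4\,\phi_1*\phi_2$. Fix $y\in\E^d$, write $\bar x=(x_3,\dots,x_d)$ and $\theta'=2ny_3-2\theta$, and put
\[
W(\bar x,\theta)=\iint\Phi_1(x,\theta)\,\Phi_2(y-x,\theta')\,dx_1\,dx_2 .
\]
Then
\[
(\phi_1*\phi_2)(y)=\int W(\bar x,nx_3)\,d\bar x,\qquad W(\bar x,\theta+\pi)=-W(\bar x,\theta).
\]

The function $W$ has bounded support in $\bar x$. We claim that it is Gevrey, uniformly in $y$ and $n$. By the second formula for $\Phi_i$, it is the integral over $s,s'\in[-1,1]$ of the sum of the values
\[
\tfrac14\lambda^2\cos\theta\cos\theta'\,\chi_1(x)\chi_2(y-x)/|J|
\]
at the solutions $(x_1,x_2)$ of the system
\[
|x|^2-s\lambda\chi_1(x)\cos\theta=1,\qquad|y-x|^2-s'\lambda\chi_2(y-x)\cos\theta'=1 ,
\]
where $J$ is the Jacobian of this system. For each of the four choices of signs, consider the convex set on which $|x\pm e_1|<1/5$ and $|y-x\pm e_2|<1/5$. There the Jacobian matrix is within distance $1$ of a fixed matrix $\operatorname{diag}(\pm2,\pm2)$. So the set contains at most one solution, and this solution is a uniformly Gevrey function of $(\bar x,\theta)$. The cut-offs vanish near the boundary of the set. The claim follows.

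In the Fourier series $W=\sum_jW_j(\bar x)e^{ij\theta}$ only odd $j$ occur. In particular $j\ne0$. Integrating by parts in $x_3$ about $c\sqrt{|j|n}$ times gives
\[
\Bigl|\int W_j(\bar x)e^{ijnx_3}\,d\bar x\Bigr|\le Ce^{-c\sqrt{|j|n}} .
\]
Summation over $j$ completes the proof.
\end{proof}

\begin{remark}\label{half}
Let $d=2$, replace both cosines by $1$, and let $\lambda\to0$. The same formulas give $\Delta(K^+,K^-)\ge c\lambda$ and $\|g_{K^+}-g_{K^-}\|_\infty=O(\lambda^2)$. So $\alpha\le1/2$ in Theorem~\ref{main}.
\end{remark}

For Theorem~\ref{smooth} we use the entire function $F_K(\xi)=\int_Ke^{\ip{\xi}{x}}\,dx$, $\xi\in\mathbb C^d$. As in \cite{B16}, its large zeros on the complex line through $u$ tell which of the curvatures in the directions $\pm u$ is larger. To pass from one line to another we use a plurisubharmonic function which counts, approximately, the zeros of $F_K$ not shared by $F_H$. The comparison of its growth along different lines is in the spirit of Sibony and Wong \cite{SW}.

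\begin{proof}[Proof of Theorem~\ref{smooth}]
We may assume that $\eps$ is small. Let $a_K(u)$ be the square root of the product of the principal radii of $K$ in the direction $u\in\Sp^{d-1}$. For $\operatorname{Im}z\ge0$ and $|z|\ge1$ we have the classical expansion
\begin{equation}\label{asym}
\frac{z^{(d+1)/2}F_K(zu)}{(2\pi)^{(d-1)/2}}
=e^{zh_K(u)}\bigl(a_K(u)+O(\tfrac1{|z|})\bigr)+i^{d+1}e^{-zh_K(-u)}\bigl(a_K(-u)+O(\tfrac1{|z|})\bigr).
\end{equation}
We recall why it is uniform. By the Morse lemma, the section of $K$ at height $s$ in the direction $u$ has volume $[(h_K(u)-s)(s+h_K(-u))]^{(d-1)/2}b(s)$. Any prescribed number of derivatives of $b$ are uniformly bounded if $r$ is large. Write $b$ as a polynomial plus a function vanishing to high order at both endpoints. The polynomial contributes a Bessel function and its derivatives, to which Hankel's expansion applies. The remainder is estimated by integration by parts. The lower half-plane is covered by complex conjugation.

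The hypothesis on the covariograms gives
\begin{equation}\label{prod}
|F_K(\xi)F_K(-\xi)-F_H(\xi)F_H(-\xi)|\le C\eps e^{2R|\xi|}.
\end{equation}
For $\xi=itu$ with $t$ real, the left side is $\bigl||F_K|^2-|F_H|^2\bigr|$ and is $O(\eps)$. By \eqref{asym}, the maximum and minimum of $(2\pi)^{1-d}t^{d+1}|F_K(itu)|^2$ over $t\in[t_0,t_0+C]$ are $(a_K(u)\pm a_K(-u))^2+O(1/t_0)$. Taking $t_0=\eps^{-1/(d+2)}$, we find that
\begin{equation}\label{pairs}
\{a_K(u),a_K(-u)\}\ \text{ and }\ \{a_H(u),a_H(-u)\}\ \text{ agree up to }O(\eps^{1/(2d+4)}).
\end{equation}

Put $\sigma=|\log\eps|^{-1/3}$. Suppose that $|a_K-a_H|\le\sigma$ everywhere, or that $|a_K-a_{-H}|\le\sigma$ everywhere. Then the corresponding area measures differ by $O(\sigma)$ on all Borel sets. The stability theorem for Minkowski's problem \cite[Theorem~7.2.2]{S} gives $\Delta(K,H)=O(\sigma^{1/d})$, as required. It remains to exclude the existence of $u_1,u_2$ with
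\[
|a_K(u_1)-a_{-H}(u_1)|>\sigma,\qquad|a_K(u_2)-a_H(u_2)|>\sigma .
\]
The first inequality persists, with $\sigma/2$, on a cap $\Gamma$ of radius $c\sigma$ about $u_1$.

Put $L_K(u)=\log(a_K(-u)/a_K(u))$. By \eqref{asym} and Rouch\'e's theorem, the large zeros of $z\mapsto F_K(zu)$ in the upper half-plane correspond to the terms of an arithmetic progression with step $2\pi i/w_K(u)$ and real part $L_K(u)/w_K(u)$. Each is within $O(1/|z|)$ of its term. By \eqref{pairs} we have $|L_K(u_2)-L_H(u_2)|\ge c\sigma$. So \eqref{width} and \eqref{asym}, applied to $H$, give
\begin{equation}\label{big}
|F_H(zu_2)|\ge c|z|^{-d}\qquad\text{if }F_K(zu_2)=0,\ |z|\ge C/\sigma .
\end{equation}
For $u\in\Gamma$ the same argument bounds $|F_H(-zu)|$ from below. Then \eqref{prod} gives
\begin{equation}\label{small}
|F_H(zu)|\le\eps e^{C|z|}\qquad\text{if }u\in\Gamma,\ F_K(zu)=0,\ |z|\ge C/\sigma .
\end{equation}

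Let $T=\sigma^{-5/2}$ and $n=\lceil C_1T\rceil$. For $\xi\in\mathbb C^d$ with $|\xi|<T$ define
\[
U(\xi)=\sum_{|s|<2,\ F_K(s\xi)=0}\log^+\frac{|F_H(s\xi)|}{|s|^n},
\]
where the zeros $s\in\mathbb C$ are counted with multiplicity. The function $F_K$ has no zeros in a ball of radius $c$ about $o$. If the constant $C_1$ is large, the terms with $|s|\ge3/2$ vanish. Thus $U$ is locally the sum of a continuous plurisubharmonic function of $(\xi,s)$ over the roots of a Weierstrass polynomial. Hence $U$ is plurisubharmonic.

Let $\xi$ be a complex multiple of some $u\in\Gamma$. The zeros with $|s\xi|\ge C/\sigma$ have $|s|\ge1/T$. By \eqref{small} they contribute nothing, since $|\log\eps|=\sigma^{-3}$ is much larger than $T\log T$. By Jensen's formula there are $O(1/\sigma)$ other zeros, and each contributes $O(n\log T)$. So
\begin{equation}\label{Uup}
U(\xi)\le Cn\sigma^{-1}\log T .
\end{equation}
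Now let $\xi$ be a complex multiple of $u_2$ with $c\sigma T\le|\xi|<T$. There are at least $c\sigma T$ zeros with $1/4\le|s|\le1/2$, and by \eqref{big} each contributes at least $cn$. So
\begin{equation}\label{Ulow}
U(\xi)\ge cn\sigma^{-3/2}.
\end{equation}

Choose a unit vector $v\perp u_1$ such that $u_2$ lies in the span of $u_1$ and $v$. Consider the analytic disc
\[
\xi(w)=\frac T2\Bigl(wu_1+c_1\sigma\,\frac{w^2+1}2\,v\Bigr),\qquad|w|\le1 .
\]
For $w=e^{i\theta}$ this is a multiple of $u_1+c_1\sigma\cos\theta\,v$. If $c_1$ is small, \eqref{Uup} therefore holds on the boundary of the disc, and by the maximum principle on all of it. As $w$ runs over the unit circle and the interval $[-1,1]$, the point $\xi(w)$ meets the complex line through each real unit vector in the span of $u_1$ and $v$. Moreover $|\xi(w)|\ge c\sigma T$ for these $w$. So \eqref{Ulow} holds at some point of the disc. For small $\sigma$ this contradicts \eqref{Uup}.
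\end{proof}

\section{Reconstruction from noisy data}

\begin{proof}[Proof of Corollary~\ref{noise}]
\emph{Part I.} Divide $[-2R,2R]^2$ into equal squares with side of order $k^{-1/2}$. Each contains about $k$ sample points. Let $\widehat g$ be the average of the data on each square, and $0$ outside. The Lipschitz property of $g_K$ and the usual bound for a maximum of Gaussian variables show that $\|\widehat g-g_K\|_\infty$ has expectation $O(k^{-1/2}\sqrt{\log k})$.

Let $\widehat K_k$ minimize $\|\widehat g-g_L\|_\infty$ over the bodies $L$ of a finite $k^{-1}$-net of $\KK^2(R)$ in the Hausdorff metric. Then
\[
\|g_{\widehat K_k}-g_K\|_\infty\le2\|\widehat g-g_K\|_\infty+O(1/k).
\]
Theorem~\ref{main} and Jensen's inequality give the assertion.

\emph{Part II.} Apply Theorem~\ref{unstable} with $r=2$ and $n=\lceil C(\log k)^2\rceil$. If $C$ is large, the vectors of exact sample values for $K_n$ and $H_n$ are at Euclidean distance at most $1$. The two laws of the data then have total variation distance at most $1/2$. Since $\Delta$ satisfies the triangle inequality, every estimator has expected error at least $\Delta(K_n,H_n)/4\ge c(\log k)^{-6}$ for one of the two bodies.
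\end{proof}

\end{document}
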